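\documentclass[a4paper]{amsart}
\usepackage{amssymb, mathrsfs, parskip}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Dhat}{\widehat{D}}
\newcommand{\sHom}{\mathscr{H}\!om}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dlog}{dlog}

\newtheoremstyle{mythm}{}{}{\itshape}{}{\bfseries}{}{ }
  {\thmnumber{#2.\hspace{1.5mm}}\thmname{#1}\thmnote{ {\mdseries(#3)}}.}
\newtheorem*{theorem*}{Theorem}
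\numberwithin{equation}{subsection}
\theoremstyle{mythm}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\title{Canonical lifts of families of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every family of ordinary Calabi--Yau varieties over a $p$-adic base $S$ is shown to have a canonical lift to
the Witt vectors $W(S)$. There is no condition on $p$, the dimension, torsion, polarizations or obstructions,
and the fibers may degenerate log smoothly. This extends theorems of Borger and Gurney on elliptic curves and
abelian schemes, and of Brantner and Taelman on varieties over perfect fields. The proof attaches a
multiplicative period to the family, shows that lifting the family is the same as lifting its period, and takes
the Teichm\"uller lift. An example shows that the construction does not extend to families whose fibers are
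only Frobenius split.
\end{abstract}

\maketitle

\section{}

Throughout, $p$ is a prime, possibly $2$. For a scheme $S$ on which $p$ is nilpotent, we write $W_n(S)$ for its
scheme of $p$-typical Witt vectors of length $n+1$, and $W(S)$ for the ind-scheme $\colim_n W_n(S)$, with its
Frobenius map $F$.

By a Calabi--Yau family over $S$ we mean, for now, a smooth proper $S$-scheme $X$ whose geometric fibers are
connected and have trivial canonical bundle. We call it ordinary if on each geometric fiber the sheaves $d\sO$
and $d\Omega^1$ have no cohomology. This is $2$-ordinarity in the sense of~\cite{BT}, and it is implied by
ordinarity in the sense of Bloch and Kato~\cite{BK}. For abelian varieties and K3 surfaces it is the usual
notion.

To such a family we will attach a period $q(X)$, which is a map from a complex of $p$-adic local systems on $S$
to the $p$-adic completion of $\sO_S^\times$. We will also attach a second family $\psi(X)$ over $S$, with period
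$q(X)^p$, which modulo $p$ is the Frobenius pull-back of $X$. For an elliptic curve, $\psi(X)$ is the quotient by
the canonical subgroup. Our aim is the following result.

\begin{theorem*}
Every ordinary Calabi--Yau family $X$ over $S$ has a lift $\widetilde{X}$ to $W(S)$ whose period is identified
with the Teichm\"uller lift of $q(X)$, and this determines $\widetilde{X}$ up to unique isomorphism. The
assignment $X\mapsto\widetilde{X}$ is the only way of choosing, compatibly with base change, lifts to $W(S)$
together with isomorphisms $\psi(\widetilde{X})\to F^*(\widetilde{X})$ reducing to the identity modulo $p$.
\end{theorem*}

The full statement is in section~\ref{sec-statement}. There $S$ can be any $p$-adic formal scheme or $p$-adic
sheaf, and in the first assertion $X$ need only be log smooth of Cartier type. So semistable degenerations are
included. In~\ref{subsec-epilogue} we show, for every $p$, that the canonical lift does not extend to families
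satisfying only the condition on $d\sO$.

Canonical lifts of families were constructed by Borger and Gurney for elliptic curves~\cite{BG1} and then for
abelian schemes~\cite{BG2}. We recover their lifts in~\ref{subsec-comparison}. For Calabi--Yau varieties there
are two main precedents. Achinger and Zdanowicz~\cite{AZ} work in families, but modulo $p^2$, and they ask for a
logarithmic theory (\S1.7 of their paper). Brantner and Taelman~\cite{BT} work modulo all powers of $p$, but with
the infinitesimal deformations of one variety over a perfect field $k$, and they assume that
$H^{\dim X}(X_{\bar k},\bZ_p)$ is torsion free.

In that infinitesimal setting our period is theirs, and it goes back to Nygaard~\cite{Nygaard} for K3 surfaces.
The use of $\dlog$ and Serre duality to compute its derivative also comes from these papers. What we add is the
construction of the period over an arbitrary base, where there is no central fiber to compare with, and the
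Serre--Tate theorem in that generality. The torsion hypothesis is removed by twisting with an orientation sheaf.

\section{Background on sheaves and Witt vectors}

\subsection{$p$-adic complexes}
\label{subsec-complexes}

Sheaves are taken for the \'etale topology, and we identify the \'etale sites of schemes related by a universal
homeomorphism. Let $D(S)$ be the derived $\infty$-category of abelian sheaves on a scheme $S$. Tensor products of
sheaves and complexes are derived, and over $\bZ$ unless marked otherwise.

Let $\Dhat(S)$ be obtained from $D(S)$ by inverting the maps which become isomorphisms after tensoring with
$\bF_p$. It is equivalent to the category of derived $p$-complete objects, and $\Map$ will denote its mapping
spaces. A complex which is locally killed by a power of $p$ is complete, so maps into it are the same in $D(S)$
and in $\Dhat(S)$. Pull-back, push-forward and tensor product pass to $\Dhat$. For proper morphisms, base change
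and the projection formula hold in $\Dhat$, because they hold modulo $p$. (All our complexes are bounded
modulo~$p$.)

We call $K\in\Dhat(S)$ \emph{lisse} if $K\otimes\bF_p$ is bounded and its cohomology sheaves are locally constant
with finite stalks. If $K$ is lisse and $p$ is nilpotent on $S$, then $K\otimes\sO_S$ is a perfect complex. A
lisse $\bZ_p$-sheaf $\chi=(\chi_m)_m$ of rank one is regarded as the object $R\lim_m\chi_m$, so that
$\chi\otimes\bZ/p^m=\chi_m$.

The absolute Frobenius in characteristic $p$ is written $\Fr$. The next lemma is standard.

\begin{lemma}\label{lem-unit}
Let $E$ be a perfect complex on an $\bF_p$-scheme $S$, and let $\varphi\colon\Fr^*E\to E$ be an isomorphism. Let
$E^\varphi$ be the fiber of the $\bF_p$-linear map $1-\varphi\colon E\to E$. Then the cohomology sheaves of
$E^\varphi$ are locally constant with finite stalks, and $E^\varphi\otimes_{\bF_p}\sO_S\to E$ is an isomorphism.
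\end{lemma}

\begin{proof}
We may assume $S$ is affine. The top cohomology module of $E$ is finitely presented and isomorphic to its
Frobenius pull-back. So its Fitting ideals are finitely generated and equal to their squares, and it is locally
free. By truncation and induction we may assume that $E$ is a vector bundle, of rank $r$ say. For any section
$a$, the equation $x-\varphi(x)=a$ then defines a finite \'etale cover of degree $p^r$. Thus $E^\varphi$ is a
local system of rank $r$. The last assertion can be checked on geometric fibers, where it is Lang's theorem.
\end{proof}

\subsection{Log structures}

We follow Kato~\cite{Kato}. A \emph{base} is a fine log scheme $S$ on which $p$ is locally nilpotent. For any
fine log scheme $Y$ we put $G_Y=M_Y^{\mathrm{gp}}$, and all differential forms are logarithmic. A reader who
wants only smooth families can take all log structures to be trivial, so that $G_Y=\sO_Y^\times$.

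A \emph{thickening} $S\to S'$ is a strict closed immersion of bases whose ideal $I$ is nilpotent locally on $S$.
It gives an exact sequence
$$
0\to 1+I\to G_{S'}\to G_S\to 0.
$$

\subsection{Witt vectors}

Let $S$ be a base. The kernel of $W_n\sO_S\to\sO_S$ is nilpotent locally on $S$, and so is $p$. Put
$$
U_n=U_{n,S}=\ker\big((W_n\sO_S)^\times\to\sO_S^\times\big).
$$
This sheaf is locally killed by a power of $p$. As usual, $W_n(S)$ is given the log structure associated to the
composition of $M_S\to\sO_S$ with the Teichm\"uller map. Then $S\to W_n(S)$ is a thickening, and
\begin{equation}\label{eq-split}
G_{W_n(S)}=G_S\times U_n.
\end{equation}
We write $m\mapsto[m]$ for the inclusion of the first factor. The map $F\colon W_n(S)\to W_{n+1}(S)$ extends to
the log structures by $F[m]=[m]^p$. Modulo $p$ it is $\Fr$ followed by the inclusion.

A family over $W(S)$ means a compatible system of families over the $W_n(S)$. In the same way, a family over a
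$p$-adic formal scheme, or over a $p$-adic sheaf in the sense of~\cite[\S2]{BG1}, is a compatible system of
families over schemes. So any construction which commutes with base change extends to these more general bases.

\section{The period of an ordinary family}

\subsection{Ordinary Calabi--Yau families}

From now on, a \emph{Calabi--Yau family} of dimension $d$ over a base $S$ is a morphism $f\colon X\to S$ of fine
log schemes such that
\begin{enumerate}
\item[(i)] $f$ is proper, log smooth, integral, and of Cartier type modulo $p$;
\item[(ii)] the geometric fibers are connected Gorenstein schemes of dimension $d$ with trivial dualizing sheaf.
\end{enumerate}
Condition (i) holds for proper morphisms which are smooth or semistable. It implies that $f$ is flat
\cite[4.5]{Kato}. Let $B^i\subset Z^i\subset\Omega^i_{X/S}$ denote the exact and the closed forms. We call $X$
\emph{ordinary} if
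$$
H^*(X_s,B^1)=H^*(X_s,B^2)=0
$$
for every geometric fiber $X_s$. All these conditions are stable under base change. A \emph{lift} of $X$ along a
thickening means a log smooth lift. It satisfies the same conditions, because it has the same fibers and the
same characteristic monoids $M/\sO^\times$.

Suppose $p=0$ on $S$. Factor the Frobenius of $X$ as
$$
X\xrightarrow{\ \Fr_{X/S}\ }X^{(p)}\xrightarrow{\ \pi\ }X.
$$
Cartier type means that $\Fr_{X/S}$ is exact. The Cartier isomorphism \cite[4.12]{Kato} gives exact sequences of
$\sO_{X^{(p)}}$-modules
$$
0\to B^i\to Z^i\xrightarrow{\ C\ }\Omega^i_{X^{(p)}/S}\to0,\qquad
0\to Z^{i-1}\to\Omega^{i-1}_{X/S}\to B^i\to0.
$$
By descending induction on $i$, the sheaves $B^i$ and $Z^i$ are flat over $S$, commute with base change, and
have perfect direct images. A perfect complex with zero fibers vanishes. So for $X$ ordinary we have
\begin{equation}\label{eq-ordinary}
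Rf_*B^1=Rf_*B^2=0.
\end{equation}

In the rest of this section, $f\colon X\to S$ is an ordinary Calabi--Yau family of dimension $d$ over any base.

\begin{lemma}\label{lem-slope-zero}
The object $Rf_*\bZ$ of $\Dhat(S)$ is lisse. For every quasi-coherent sheaf $I$ on $S$, the map
$Rf_*f^{-1}I\to Rf_*f^*I$ is an isomorphism.
\end{lemma}

\begin{proof}
Filtering $I$ by powers of $p$, we may assume $p=0$ on $S$. By~\eqref{eq-ordinary}, lemma~\ref{lem-unit} applies
to $E=Rf_*\sO_X$ with its Frobenius. The Artin--Schreier sequence gives $E^\varphi=Rf_*\bF_p$. By the two
projection formulas, the map in question is $E^\varphi\otimes_{\bF_p}I\to E\otimes_{\sO_S}I$.
\end{proof}

In particular, a fiber over an algebraically closed field $k$ has
$H^*(X_s,\bF_p)\otimes_{\bF_p}k=H^*(X_s,\sO)$. By Serre duality, $H^*(X_s,\bF_p)$ is therefore a Poincar\'e
duality algebra of dimension $d$. As for a manifold, duality with integral coefficients can require a twist.

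Define an \emph{orientation} of $X$ to be a lisse $\bZ_p$-sheaf $\chi$ of rank one on $X$, with $\chi_1$ constant
on the geometric fibers, together with compatible isomorphisms $\tr\colon R^df_*\chi_m\to\bZ/p^m$. By proper
base change, $\chi_1$ becomes constant over an \'etale cover of $S$.

\begin{lemma}\label{lem-orientation}
An orientation exists and is unique up to unique isomorphism. In particular it commutes with base change.
\end{lemma}

\begin{proof}
It is enough to prove this for the pairs $(\chi_m,\tr)$ of each fixed level $m$.

First let $S$ be a geometric point. We follow Serre's treatment of Poincar\'e groups
\cite[I, \S4.5]{Serre}. Let $\Pi$ be the maximal pro-$p$ quotient of $\pi_1(X)$. For a finite $p$-primary
$\Pi$-module $E$, put
$$
T^i(E)=\Hom(H^{d-i}(X,E),\bQ/\bZ).
$$
Any such $E$ is a successive extension of copies of $\bF_p$. Hence $T^i=0$ for $i<0$, and the five lemma shows
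that cup product gives $T^i(E)\cong H^i(X,E^\vee)$ when $pE=0$. The functor $T^0$ is left exact, so it has the
form $\Hom_\Pi(-,D)$ for a discrete $p$-primary module $D$. Explicitly,
$$
D[p^m]=\colim_N T^0(\bZ/p^m[\Pi/N]),
$$
where $N$ runs over the open normal subgroups. If $X_N$ denotes the corresponding cover of $X$, then
$$
\colim_N T^i(\bF_p[\Pi/N])\cong\colim_N H^i(X_N,\bF_p).
$$
This is $\bF_p$ for $i=0$ and zero for $i=1$. So $D[p]$ has order $p$, and the long exact sequence shows that
$p\colon D[p^{m+1}]\to D[p^m]$ is surjective. Thus $D[p^m]$ is cyclic of order $p^m$. An orientation of level $m$
is now the same as a $\Pi$-module $\chi_m$ with an isomorphism to $D[p^m]$. This settles the case of a point.

In general, proper base change shows that the sheaf $\chi_m$ on a geometric fiber $X_s$ extends over an \'etale
neighborhood of $s$, with $\chi_1$ constant. The sheaf $R^df_*\chi_m$ is locally constant by
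lemma~\ref{lem-slope-zero}, so $\tr$ extends as well. Likewise, the unique isomorphism between two orientations on
$X_s$ extends uniquely to a neighborhood. The local orientations therefore glue.
\end{proof}

\subsection{The period}

Define an exact functor $\Theta\colon D(X)\to\Dhat(S)$ by
$$
\Theta(K)=Rf_*(\chi\otimes K)[d].
$$
Since $R^if_*\chi_m=0$ for $i>d$, the orientation gives a map $\Theta(\bZ)\to\bZ$. It therefore gives a map
$$
\tr\colon\Theta(f^{-1}N)=\Theta(\bZ)\otimes N\to N,
$$
natural in $N$. For $I$ quasi-coherent, $\Theta(f^{-1}I)\to\Theta(f^*I)$ is an isomorphism. Indeed, we may assume
that $pI=0$ and that $\chi_1$ is constant, and then this is lemma~\ref{lem-slope-zero}. So we also have an
$\sO_S$-linear map $\tr\colon\Theta(f^*I)\to I$.

For a vector bundle $V$ on $X$, the induced map
\begin{equation}\label{eq-duality}
\RHom_{\sO_X}(V,f^*I)\to\RHom_{\sO_S}(\Theta(V),I)
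\end{equation}
is an isomorphism. By the projection formula, it is enough to see that the pairing
$Rf_*(V^\vee)\otimes_{\sO_S}\Theta(V)\to\sO_S$ of perfect complexes is perfect. On each geometric fiber this is
Serre duality.

The map $f^{-1}\sO_S\to\sO_X$ is injective because $f$ is flat, and $f^{-1}(G_S/\sO_S^\times)\to
G_X/\sO_X^\times$ is injective because $f$ is integral. So we have an exact sequence
$$
0\to f^{-1}G_S\to G_X\to Q_X\to0,
$$
which defines $Q_X$. Put $L_X=\Theta(Q_X)[-1]$. The \emph{period} of $X$ is the composition
$$
q(X)\colon L_X\longrightarrow\Theta(f^{-1}G_S)\xrightarrow{\ \tr\ }G_S
$$
in $\Dhat(S)$, where the first arrow is the boundary map. It is functorial for cartesian squares of families. Our
next goal is to show that $L_X$ is lisse.

\begin{lemma}\label{lem-invariance}
Let $g\colon T\to S$ be a thickening, or let $p=0$ on $S$ and $g=\Fr$. Then $g^{-1}L_X\to L_{X_T}$ is an
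isomorphism.
\end{lemma}

\begin{proof}
The assertion can be checked modulo $p$ and on stalks. So we may assume $S=\Spec R$ with $R$ strictly henselian,
and we may ignore $\chi$. The sheaf $Q_X$ is an extension of the relative characteristic sheaf
$G_X/(\sO_X^\times\cdot f^{-1}G_S)$ by $\sO_X^\times/f^{-1}\sO_S^\times$. The relative characteristic sheaf
commutes with base change, so only the subsheaf matters. As $f$ is integral, the scheme underlying $X_T$ is the
usual fiber product. We can thus forget the log structures.

Consider the $R$-algebras $A$ for which $\Spec A\to\Spec R$ is a universal homeomorphism. They are strictly
henselian. Put
$$
P(A)=\cone\big(R\Gamma(X,\bF_p)\otimes A^\times\to R\Gamma(X_A,\bG_m)\otimes\bF_p\big).
$$
We must show that $g$ induces an isomorphism on $P$.

If $I\subset A$ has square zero, the fiber of $P(A)\to P(A/I)$ is the cone of
$R\Gamma(f^{-1}I)\to R\Gamma(f^*I)$, tensored with $\bF_p$. It vanishes by lemma~\ref{lem-slope-zero}. This proves
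the lemma for thickenings. Since $P$ commutes with filtered colimits, it also gives $P(A)=P(A/I)$ for every nil
ideal $I$.

Next let $A\to A'$ be a finite free map between two such algebras. The cohomology of $\bG_m$ satisfies fppf
descent \cite[11.7]{Brauer}. We have $A^\times=R\Gamma(\Spec A,\bG_m)$, and $R\Gamma(X,\bF_p)$ is a perfect
complex. Hence $P(A)$ is the totalization of the complexes $P(A'\otimes_A\cdots\otimes_AA')$. Each multiplication
map $A'\otimes_A\cdots\otimes_AA'\to A'$ has nil kernel, so this cosimplicial object is constant. Therefore
$P(A)=P(A')$.

Now suppose $p=0$. The ring $A[t_a:a\in A]/(t_a^p-a)$ is a filtered union of algebras $A'$ of this kind.
Iterating the construction countably many times and dividing by the nilradical produces the perfection $A_\perf$.
So $P(A)=P(A_\perf)$. The Frobenius of $R$ induces an isomorphism on perfections, and the lemma follows.
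\end{proof}

For smooth morphisms the next lemma is due to Artin and Milne \cite[\S2]{AM}.

\begin{lemma}\label{lem-AM}
If $p=0$ on $S$, the following sequence is exact:
$$
0\longrightarrow G_{X^{(p)}}\xrightarrow{\ \Fr_{X/S}^*\ }G_X\xrightarrow{\ \dlog\ }Z^1
\xrightarrow{\ C-\pi^*\ }\Omega^1_{X^{(p)}/S}\longrightarrow0.
$$
\end{lemma}

\begin{proof}
We work with stalks at a geometric point $x$, and we identify $\sO_{X^{(p)}}$ with $Z^0\subset\sO_X$. The first
map is injective on units. It is injective modulo units because $\Fr_{X/S}$ is exact.

Suppose $\dlog m=0$. Let $\overline{Q}$ be the stalk of the relative characteristic sheaf. There is a residue map
$\Omega^1_{X/S,x}\to k(x)\otimes_{\bF_p}\overline{Q}/p\overline{Q}$ sending $\dlog m$ to the class of $m$. So $m$
is the product of a $p$-th power, a section of $G_S$, and a unit $u$ with $du=0$. All three come from
$G_{X^{(p)}}$.

By \cite[3.5]{Kato}, $X$ is locally \'etale over the base change to $S$ of a map of monoid algebras, and
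$\Omega^1_{X/S}$ has a basis $\dlog t_1,\dots,\dlog t_r$ with the $t_i$ monomials. The dual derivations
$\partial_i$ multiply each monomial by an element of $\bF_p$. So they commute and satisfy
$\partial_i^p=\partial_i$. For $b_i\in\sO_{X^{(p)}}$ we have
$$
(C-\pi^*)\Big(\sum b_i\dlog t_i\Big)=\sum(b_i-b_i^p)\,\pi^*\dlog t_i .
$$
Hence $C-\pi^*$ is surjective. It kills the image of $\dlog$ by the definition of $C$.

Finally, let $\eta=\sum\eta_i\dlog t_i$ be a closed form killed by $C-\pi^*$. Write
$\eta=\sum b_i\dlog t_i+dh$ with $b_i\in\sO_{X^{(p)}}$. Then $b_i=\eta_i^p$ and
$\partial_i^{p-1}\eta_i=\partial_ih$, so that $\eta_i^p+\partial_i^{p-1}\eta_i=\eta_i$. By Jacobson's formula, the
commuting operators $\nabla_i=\partial_i-\eta_i$ satisfy $\nabla_i^p=\nabla_i$. So the local ring $\sO_{X,x}$ is
the direct sum of their joint eigenspaces, with eigenvalues in $\bF_p$. One of the components of $1$ is a unit
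$u$. If $\nabla_iu=a_iu$ with $a_i\in\bZ$, then $\eta=\dlog(u\prod t_i^{-a_i})$.
\end{proof}

\begin{proposition}\label{prop-lisse}
The complex $L_X$ is lisse and commutes with arbitrary base change. The map
$$
\dlog\colon\Theta(Q_X)\otimes\sO_S\to\Theta(\Omega^1_{X/S})
$$
is an isomorphism.
\end{proposition}

\begin{proof}
First suppose $p=0$ on $S$. Working locally, we may assume that $\chi_1$ is constant. Let $\nu$ be the kernel of
$C-\pi^*$. Multiplication by $p$ on $Q_X$ factors as
$$
Q_X\xrightarrow{\ \pi^*\ }Q_{X^{(p)}}\xrightarrow{\ \Fr_{X/S}^*\ }Q_X.
$$
By lemma~\ref{lem-invariance}, the first map becomes an isomorphism under $\Theta$. By lemma~\ref{lem-AM}, the
second is injective with cokernel $\nu$. So $\dlog$ identifies $\Theta(Q_X)\otimes\bF_p$ with $Rf_*\nu[d]$.

Put $E=Rf_*\Omega^1_{X/S}$. By~\eqref{eq-ordinary}, the inclusion $Rf_*Z^1\to E$ and the map
$C\colon Rf_*Z^1\to\Fr^*E$ are both isomorphisms. Together they give an isomorphism $\varphi\colon\Fr^*E\to E$,
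and lemma~\ref{lem-AM} gives $Rf_*\nu=E^\varphi$. By lemma~\ref{lem-unit}, $L_X$ is lisse and $\dlog$ is an
isomorphism.

For general $S$, lemma~\ref{lem-invariance} now shows that $L_X$ is lisse. So $\dlog$ is a map of perfect
complexes, and it is an isomorphism because it is one modulo $p$. For any $g\colon T\to S$, the map
$g^{-1}L_X\to L_{X_T}$ is a map of lisse complexes. By coherent base change it becomes an isomorphism after
tensoring with $\sO_T$, and so it is an isomorphism.
\end{proof}

\section{Statement of the theorem}
\label{sec-statement}

Let $X$ be an ordinary Calabi--Yau family over $S$, and let $S\to S'$ be a thickening. The space of \emph{lifts of
$q(X)$} to $S'$ is the fiber over $q(X)$ of
$$
\Map(L_X,G_{S'})\to\Map(L_X,G_S).
$$
If $X'$ lifts $X$, then $L_{X'}=L_X$ and $q(X')$ is a lift of $q(X)$. We will see in theorem~\ref{thm-ST} that
this gives an equivalence between lifts of $X$ and lifts of $q(X)$.

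Two lifts of periods are available for free. The first is the composition $[q(X)]$ of $q(X)$ with the
Teichm\"uller maps $G_S\to G_{W_n(S)}$. For the second, write $X_{\bF_p}$ for the reduction of $X$ modulo $p$.
The composition $q(X)^p$ of $q(X)$ with the $p$-th power map of $G_S$ lifts the period of $\Fr^*X_{\bF_p}$. We let
$\psi(X)$ be the corresponding lift of $\Fr^*X_{\bF_p}$ to $S$. It commutes with base change.

Let $\mathscr{X}=(\mathscr{X}_n)_n$ be a lift of $X$ to $W(S)$. The families $\psi(\mathscr{X}_n)$ and
$F^*(\mathscr{X}_{n+1})$ over $W_n(S)$ have the same reduction modulo $p$. A \emph{Frobenius structure} on
$\mathscr{X}$ is a compatible system of isomorphisms $\psi(\mathscr{X}_n)\to F^*(\mathscr{X}_{n+1})$ reducing to
the identity modulo $p$.

\begin{theorem*}
Let $X$ be an ordinary Calabi--Yau family over a base $S$, or over a $p$-adic formal scheme or $p$-adic sheaf.
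\begin{enumerate}
\item[(a)] There is a lift $\widetilde{X}$ of $X$ to $W(S)$ together with an identification
$q(\widetilde{X})\simeq[q(X)]$ of lifts of $q(X)$. This pair is unique up to unique isomorphism, and it commutes
with base change.
\item[(b)] The lift $\widetilde{X}$ has a Frobenius structure which commutes with base change. If $S$ is a reduced
$\bF_p$-scheme or a $p$-adic formal scheme flat over $\bZ_p$, then $\widetilde{X}$ is the only lift of $X$ with a
Frobenius structure, up to unique isomorphism.
\item[(c)] Suppose that every ordinary Calabi--Yau family with trivial log structures is assigned a lift to the
Witt vectors of its base and a Frobenius structure on it, compatibly with base change. Then this assignment is
uniquely isomorphic to $X\mapsto\widetilde{X}$.
\end{enumerate}
\end{theorem*}

We call $\widetilde{X}$ the \emph{canonical lift}. The isomorphisms in (b) and (c) are required to respect the
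Frobenius structures, and those in (c) to commute with base change. Part (a) characterizes the lift of a single
family over any base. Part (c) is the kind of uniqueness proved for elliptic curves in~\cite{BG1}. Its proof
applies unchanged to any open substack of the moduli stack, for instance to K3 surfaces alone. We do not prove a
logarithmic version of (c).

\section{Existence}

The main step is a Serre--Tate theorem over an arbitrary base. Since $X$ may be obstructed, we have to compare
obstructions as well as tangent spaces. In~\cite{BT} this is done with derived deformation theory. Here we
linearize the gerbe of local lifts.

\begin{theorem}\label{thm-ST}
Let $X$ be an ordinary Calabi--Yau family over $S$, and let $S\to S'$ be a thickening. Then $X'\mapsto q(X')$ is an
equivalence from the groupoid of lifts of $X$ to $S'$ to the space of lifts of $q(X)$ to $S'$.
\end{theorem}

\begin{proof}
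Both sides are local on $S$, and the assertion is stable under composition of thickenings. So we may assume that
the ideal $I$ has square zero. Put $J=f^*I$. Let $e\colon G_S\to I[1]$ classify the extension $G_{S'}$, and let
$e_0$ be the composition
$$
f^{-1}G_S\to f^{-1}I[1]\to J[1].
$$

\emph{Lifts of the period.} A lift of $q(X)$ is a null-homotopy of $e\circ q(X)$. Because
$$
L_X\to\Theta(f^{-1}G_S)\to\Theta(G_X)
$$
is a cofiber sequence, this is the same as an extension of $e\circ\tr\colon\Theta(f^{-1}G_S)\to I[1]$ to a map
$\Theta(G_X)\to I[1]$. Let $\mathscr{P}$ be the space of such extensions.

\emph{Lifts of the family.} For $Y$ \'etale over $X$, let $\mathscr{G}(Y)$ be the groupoid of lifts of $Y$ to $S'$.
These lifts are flat over $S'$. By \cite[3.14]{Kato}, $\mathscr{G}$ is a gerbe on $X$ banded by
$\sHom(\Omega^1_{X/S},J)$. A section $\theta$ of the band acts on the sheaf $G_{Y'}$ of a lift $Y'$ by
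\begin{equation}\label{eq-action}
m\mapsto m\cdot(1+\theta(\dlog m)).
\end{equation}

Let $\mathscr{E}(Y)$ be the space of extensions of $e_0$ to a map $G_Y\to J[1]$ on $Y$. A lift $Y'$ gives an exact
sequence
$$
0\to J\to G_{Y'}\to G_Y\to0
$$
which receives a map from $0\to f^{-1}I\to f^{-1}G_{S'}\to f^{-1}G_S\to0$. This defines a morphism
$\mathscr{G}\to\mathscr{E}$. Applying $\Theta$ and then $\tr\colon\Theta(J)\to I$ carries $e_0$ to $e\circ\tr$. So
we obtain maps
\begin{equation}\label{eq-factor}
\mathscr{G}(X)\to\mathscr{E}(X)\to\mathscr{P}.
\end{equation}
Their composition is $X'\mapsto q(X')$. Indeed, since $\Theta(f^{-1}I)=\Theta(J)$, the map of exact sequences
identifies $\Theta(f^{-1}G_{S'})$ with the fiber of the composition
$$
\Theta(f^{-1}G_S)\to\Theta(G_X)\to\Theta(J)[1].
$$
Under this identification, the boundary map $L_{X'}\to\Theta(f^{-1}G_{S'})$ is given by the null-homotopy of
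$L_X\to\Theta(G_X)$. Now apply $\tr$.

\emph{Linearization.} For a complex $K$, let $|K|$ be the space, or sheaf of spaces, attached to $\tau^{\leq0}K$ by
the Dold--Kan correspondence. This functor is right adjoint to the chain complex functor $\bZ[-]$. If $K$ is
equipped with a map to $\bZ$, write $K_{(0)}$ for the fiber of this map, and $K_{(1)}$ for the fiber of $|K|\to\bZ$
over $1$. A map over $\bZ$ which is an isomorphism on $K_{(0)}$ is an isomorphism, and so it is an equivalence on
$K_{(1)}$. We will put~\eqref{eq-factor} in this form. Define
\begin{align*}
\mathscr{A}&=\tau^{\geq-1}\bZ[\mathscr{G}],\\
\mathscr{B}&=R\sHom(G_X,J[1])\times_{R\sHom(f^{-1}G_S,J[1])}\bZ,\\
\mathscr{C}&=\RHom(\Theta(G_X),I[1])\times_{\RHom(\Theta(f^{-1}G_S),I[1])}\bZ,
\end{align*}
where $1\in\bZ$ is sent to $e_0$ in the second line and to $e\circ\tr$ in the third. The first two are complexes of
sheaves on $X$, and the third is a complex of abelian groups. We have
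\begin{align*}
\mathscr{A}_{(0)}&=\sHom(\Omega^1_{X/S},J)[1],&\mathscr{A}_{(1)}&=\mathscr{G},\\
\mathscr{B}_{(0)}&=R\sHom(Q_X,J)[1],&\mathscr{B}_{(1)}&=\mathscr{E},\\
\mathscr{C}_{(0)}&=\RHom(\Theta(Q_X),I)[1],&\mathscr{C}_{(1)}&=\mathscr{P}.
\end{align*}
The first line is the Hurewicz theorem, since the stalks of $\mathscr{G}$ are classifying spaces of abelian
groups. The others hold by definition.

By adjunction, $\mathscr{G}\to\mathscr{E}$ gives a map $\bZ[\mathscr{G}]\to\mathscr{B}$ over $\bZ$. It factors
through $\mathscr{A}$, because $\mathscr{B}$ lies in degrees $\geq-1$. The induced map
$\mathscr{A}_{(0)}\to\mathscr{B}_{(0)}$ goes from a sheaf placed in degree $-1$ to a complex in degrees $\geq-1$.
It is therefore determined by its effect on $H^{-1}$, which by~\eqref{eq-action} is
$\theta\mapsto\theta\circ\dlog$, up to sign.

We now have maps over $\bZ$
$$
R\Gamma(X,\mathscr{A})\times_{R\Gamma(X,\bZ)}\bZ\to R\Gamma(X,\mathscr{B})\times_{R\Gamma(X,\bZ)}\bZ\to\mathscr{C}
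$$
which induce~\eqref{eq-factor} on the fibers over $1$. On the fibers over $0$ their composition is, up to shift
and sign,
$$
\RHom_{\sO_X}(\Omega^1_{X/S},J)\to\RHom_{\sO_S}(\Theta(\Omega^1_{X/S}),I)\xrightarrow{\ \dlog^*\ }
\RHom(\Theta(Q_X),I).
$$
The first arrow is the isomorphism~\eqref{eq-duality}. The second is an isomorphism by
proposition~\ref{prop-lisse}.
\end{proof}

\subsection{The canonical lift}

By~\eqref{eq-split}, a lift of $q(X)$ to $W_n(S)$ is the same as a map $L_X\to U_n$, and $[q(X)]$ corresponds to the
zero map. For a lift $\mathscr{X}_n$ of $X$ to $W_n(S)$, write $u(\mathscr{X}_n)\colon L_X\to U_n$ for the second
component of its period. Passing to the limit in theorem~\ref{thm-ST} gives an equivalence
$$
u\colon\{\text{lifts of $X$ to $W(S)$}\}\xrightarrow{\ \sim\ }\lim_n\Map(L_X,U_n),
$$
which commutes with base change. The pairs in part (a) of the theorem form the fiber of $u$ over $0$. This fiber is
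contractible, which proves (a).

\subsection{Frobenius structures}

Consider the homomorphism
$$
G_{W_{n+1}(S)}\to1+pW_n\sO_S,\qquad m\mapsto F(m)/m^p,
$$
where the truncation of $m^p$ is understood. It kills the Teichm\"uller factor, so it is given by a map
$\gamma\colon U_{n+1}\to1+pW_n\sO_S$. Let $K_n=K_{n,S}$ be the kernel of $\gamma$.

Recall that $F(x)=x^p+p\delta(x)$, and that in the Buium--Joyal coordinates the map $\delta\colon W_{n+1}\to W_n$ is
the shift $(x_0,\dots,x_{n+1})\mapsto(x_1,\dots,x_{n+1})$; see \cite[\S1]{BG2}. For any $a\in W_n\sO_S$, the
equations $x_0=1$ and $\delta(x)=ax^p$ can be solved one coordinate at a time. Hence $\gamma$ is surjective. We
also see that $\delta$ gives a bijection of sheaves of pointed sets
\begin{equation}\label{eq-K}
K_n\xrightarrow{\ \sim\ }\{a\in W_n\sO_S: pa=0\}.
\end{equation}

Let $\mathscr{X}_{n+1}$ be a lift of $X$ to $W_{n+1}(S)$. The periods of $F^*(\mathscr{X}_{n+1})$ and
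$\psi(\mathscr{X}_n)$ lift the same period modulo $p$, and their ratio is $\gamma\circ u(\mathscr{X}_{n+1})$. By
theorem~\ref{thm-ST}, an isomorphism $\eta_n\colon\psi(\mathscr{X}_n)\to F^*(\mathscr{X}_{n+1})$ reducing to the
identity is the same as a null-homotopy of this ratio. So we have an equivalence
\begin{equation}\label{eq-frobenius}
\{\text{pairs }(\mathscr{X}_{n+1},\eta_n)\}\xrightarrow{\ \sim\ }\Map(L_X,K_n),
\end{equation}
compatible with $n$ and with base change. The zero maps give a Frobenius structure on $\widetilde{X}$.

\section{Uniqueness}

By~\eqref{eq-K} and~\eqref{eq-frobenius}, a lift with Frobenius structure can fail to be canonical only through
$p$-torsion in the Witt vectors. We treat first the bases where this torsion disappears in the limit, and then
the assignment as a whole.

\subsection{Uniqueness for a single family}
\label{subsec-single}

Call a ring map $R'\to R$ \emph{$n$-good} if it kills the $p^{n+1}$-torsion of $R'$. This property is preserved by
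\'etale base change on $R'$. Suppose $a\in W_n(R')$ satisfies $pa=0$. Its ghost components are killed by $p$, and
by induction its Witt components satisfy $p^{i+1}a_i=0$. So by~\eqref{eq-K}, an $n$-good thickening induces the
zero map on the sheaves $K_n$.

The lifts of $X$ with Frobenius structure form the space $\lim_n\Map(L_X,K_n)$. If $S$ is a reduced
$\bF_p$-scheme, then in Witt components we have $pa=(0,a_0^p,\dots,a_{n-1}^p)$. So the transition maps
$K_n\to K_{n-1}$ vanish, and the limit is contractible. If $S=\Spf R$ with $R$ $p$-torsion free, we take in
addition the limit over the rings $R/p^mR$. The maps $R/p^{m+n+1}R\to R/p^mR$ are $n$-good, so the limit is again
contractible. This completes the proof of (b).

For the rest of this section the log structures are trivial and $n$ is fixed. If $X$ is a family over
$S=\Spec R$, a \emph{good lift} of $X$ will mean a lift to a thickening $\Spec R'$ for which $R'\to R$ is
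$n$-good. The next lemma plays the role that flatness of the modular curve plays in~\cite{BG1}.

\begin{lemma}\label{lem-good}
If $R$ is a finitely generated ring in which $p$ is nilpotent, then $X$ has good lifts \'etale locally on $S$.
\end{lemma}

\begin{proof}
Let $A$ be the strict henselization of $R$ at a geometric point $s$. Being lisse, $L_X$ becomes over $A$ the
constant object attached to a perfect complex of $\bZ_p$-modules. It is thus a finite sum of shifts of $\bZ_p$ and
of groups $\bZ/p^a$.

The $p$-power roots of unity in $A$ are congruent to $1$ modulo the nilradical, so they have bounded order. Hence
the derived $p$-completion $\Gamma$ of $A^\times$ is a group placed in degree zero, and it has the same $p$-power
torsion as $A^\times$. The homotopy class of the period over $A$ is therefore given by finitely many elements of
the groups $\Gamma$, $\Gamma/p^a\Gamma$ and $\Gamma[p^a]=\mu_{p^a}(A)$. Elements of the first two kinds lift along
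every thickening. Let $\zeta_j\in\mu_{p^{a_j}}(A)$ be those of the third kind. After passing to an \'etale
neighborhood of $s$, we may assume $\zeta_j\in\mu_{p^{a_j}}(R)$.

Choose a surjection
$$
P=\bZ[x_1,\dots,x_r,z_1,\dots,z_t]/(z_j^{p^{a_j}}-1)_j\longrightarrow R
$$
sending $z_j$ to $\zeta_j$, and let $\mathfrak{a}$ be its kernel. By the Artin--Rees lemma, we have
$\mathfrak{a}^c\cap p^{n+1}P\subset p^{n+1}\mathfrak{a}$ for large $c$. As $P$ is $p$-torsion free, the map
$R'=P/\mathfrak{a}^c\to R$ is $n$-good. The period lifts to the strict henselization of $R'$ at $s$. By
theorem~\ref{thm-ST} so does $X$, and this lift spreads out to an \'etale neighborhood.
\end{proof}

\subsection{Uniqueness of the assignment}

By~\eqref{eq-frobenius}, an assignment as in (c) gives objects $v(X)$ of the groupoids $\Map(L_X,K_{n,S})$,
compatible with base change. It is enough to show that, for each $n$, there is a unique compatible family of
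isomorphisms $v(X)\to0$. The stack of ordinary Calabi--Yau families is locally of finite presentation, since the
conditions on the fibers are constructible. So we need only construct the family, and prove it unique, over
finitely generated rings.

Let $X'/S'$ be a good lift of $X/S$. Then $v(X)$ is the image of $v(X')$ under the map $K_{n,S'}\to K_{n,S}$, which
is zero by~\ref{subsec-single}. This gives an isomorphism $\tau_{X'}\colon v(X)\to0$. Every isomorphism
$v(X')\to0$ restricts to $\tau_{X'}$, so lemma~\ref{lem-good} gives the uniqueness.

For existence, let $g\colon T\to S$ be a map of affine schemes, and let $Y'/T'$ be a good lift of $X_T$. We claim
that $g^*\tau_{X'}=\tau_{Y'}$. Put
$$
S''=\Spec\big(\sO(S')\times_{\sO(T)}\sO(T')\big).
$$
This is a thickening of $S'$. Gluing $X'$ and $Y'$ along $X_T$ gives a family $X''$ over $S''$ which restricts to
both \cite[Tag 07RS]{Stacks}. The two isomorphisms in the claim are then both obtained from $v(X'')$ and the
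vanishing of the map of sheaves $K_{n,S''}|_T\to K_{n,T}$. So they agree.

The claim shows that the $\tau_{X'}$ are independent of the good lift and commute with base change. By
lemma~\ref{lem-good} they glue. This proves (c), and with it the theorem.

\section{Remarks and applications}

\subsection{}
\label{subsec-comparison}

We compare $\widetilde{X}$ with the known canonical lifts. Let $\mathscr{X}$ be a lift of $X$ to $W(S)$. \emph{Any
$W(S)$-morphism $W(X)\to\mathscr{X}$ extending the inclusion of $X$ determines an isomorphism
$\mathscr{X}\to\widetilde{X}$.}

Indeed, such a morphism gives maps $G_{\mathscr{X}_n}\to G_{W_n(X)}\to U_{n,X}$ which extend the projections
$f^{-1}G_{W_n(S)}\to f^{-1}U_{n,S}$. So it gives a null-homotopy of
$$
L_X\to\Theta(f^{-1}G_{W_n(S)})\to\Theta(f^{-1}U_{n,S})\to\Theta(U_{n,X}).
$$
The last arrow is an isomorphism. To see this, filter $U_n$ by the subgroups $1+V^iW$ for $i\geq1$. The graded
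pieces are copies of $\sO$ with the group laws $a+b+p^iab$. Filtering these by powers of $p$ leaves the additive
groups $p^j\sO/p^{j+1}\sO$, and lemma~\ref{lem-slope-zero} applies to them because $f$ is flat. Thus
$u(\mathscr{X})$ is trivialized, as required.

The lift of an ordinary abelian scheme constructed in \cite[Theorem A]{BG2} has a $\delta$-structure over $W(S)$,
which provides such a morphism. So its underlying family is our $\widetilde{X}$. For an elliptic curve $E$ it is
also the lift of~\cite{BG1}, by the uniqueness proved there. Restricting $F^*(\widetilde{E})$ to $S$ then shows
that $\psi(E)$ is the quotient of $E$ by its canonical subgroup.

Now let $X$ be smooth over a perfect field $k$, and assume $H^d(X_{\bar k},\bZ_p)$ is torsion free. Then $\chi$ is
the pull-back of the dual of $R^df_*\bZ_p$, and $G_S$ vanishes in $\Dhat(S)$. On artinian thickenings, $q$ is then
the period map of~\cite{BT}, and $\widetilde{X}$ is the canonical lift defined there. The torsion hypothesis is a
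real restriction. A singular Enriques surface in characteristic $2$ is ordinary with trivial canonical bundle, and
its group $H^2(X_{\bar k},\bZ_2)$ is $\bZ/2$.

\subsection{}
\label{subsec-line-bundles}

\emph{The maps $Rf_*\sO_{\widetilde{X}_n}^\times\to Rf_*\sO_X^\times$ have canonical sections in $D(S)$, compatible
in $n$.} In particular, line bundles on $X$ lift canonically to $\widetilde{X}$. Over a perfect field, compare
\cite[Theorem C]{BT}.

The trivialization of $u(\widetilde{X}_n)$ extends the map $\Theta(f^{-1}G_{W_n(S)})\to U_n$ to a map
$\Theta(G_{\widetilde{X}_n})\to U_n$. By cup product we obtain
$$
Rf_*G_{\widetilde{X}_n}\to R\sHom(\Theta(\bZ),U_n).
$$
Its restriction to $Rf_*f^{-1}U_n$ is an isomorphism, by d\'evissage in $U_n$ and Poincar\'e duality for
$H^*(X_s,\bF_p)$. Let $N$ be the kernel of $\sO_{\widetilde{X}_n}^\times\to\sO_X^\times$. Filtering by powers of
the ideal of $S$ in $W_n(S)$ and using lemma~\ref{lem-slope-zero}, we find $Rf_*f^{-1}U_n=Rf_*N$. So
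$Rf_*N\to Rf_*\sO_{\widetilde{X}_n}^\times$ has a retraction, and this gives the section.

It follows that if $X$ is smooth and projective over $S=\Spec R$, then $\widetilde{X}$ comes from a smooth
projective scheme over $\Spec W(R)$. Take a very ample line bundle with no higher cohomology. It lifts, and so do
its sections. This gives compatible embeddings $\widetilde{X}_n\subset\bP^r_{W_n(R)}$, that is, compatible points
of a Hilbert scheme. As that scheme is projective, they come from a point with values in $W(R)$. The resulting
family is smooth because the kernel of $W(R)\to R$ lies in the Jacobson radical.

\subsection{}

The coplethysm $\Delta\colon W_{m+n}(R)\to W_n(W_m(R))$ sends $[x]$ to $[[x]]$. So
$\Delta^*\widetilde{X}_{m+n}$ is a lift of $\widetilde{X}_m$ with period $[q(\widetilde{X}_m)]$. By part (a), it is
the canonical lift of $\widetilde{X}_m$. This is the coassociativity that a theory of canonical lifts is asked to
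satisfy in \cite[\S7.6]{BG1}.

\subsection{}
\label{subsec-moduli}

Let $X$ be an ordinary Calabi--Yau family over a $p$-adic formal scheme $Y$, possibly with log structure. Suppose
$Y$ is formally \'etale over the moduli stack. This means that lifting a map $T\to Y$ along a thickening is
equivalent to lifting $X_T$. Then there is a unique Frobenius lift $\phi$ on $Y$ such that $\phi^*X\cong\psi(X)$
as lifts of $\Fr^*X_{\bF_p}$. For any $T\to Y$, the map $W(T)\to Y$ classifying the canonical lift of $X_T$ is
Frobenius equivariant, by part (b).

Thus $\phi$ is defined on the whole ordinary locus, including its log smooth boundary, and modulo all powers of
$p$. For certain one-parameter families of toric hypersurfaces, Beukers and Vlasenko~\cite{BV} construct a
distinguished Frobenius lift, called excellent after Dwork, by different means.

\subsection{Epilogue: Frobenius splitting is not enough}
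\label{subsec-epilogue}

A smooth projective variety with trivial canonical bundle is Frobenius split exactly when $H^*(B^1)=0$, and this
suffices for a canonical lift modulo $p^2$; see~\cite{AZ}. Many such varieties also have some lift to $W(k)$, by
Takamatsu~\cite{Takamatsu}. One might hope that our theorem extends to them. It does not.

\begin{theorem*}
For every $p$ there is a smooth quintic threefold $X$ over a discrete valuation ring $R$ of characteristic $p$,
with ordinary generic fiber and Frobenius split special fiber, such that no lift of $X$ to $W(\Spec R)$ induces
the canonical lift of the generic fiber.
\end{theorem*}

\begin{proof}
Let $k=\overline{\bF}_p$. Smooth quintic threefolds have the same Hodge numbers in every characteristic, and their
Hodge spectral sequence degenerates \cite[XI]{SGA7}. In degree $3$ these numbers are $1,101,101,1$.

\emph{Step 1: a Frobenius split quintic with a slope strictly between $1$ and $2$.} For a plane quintic
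$g(x_1,x_2,x_3)=0$, the determinant of Frobenius on $H^1(\sO)$ is a homogeneous polynomial of degree $6(p-1)$ in the
coefficients of $g$. It is nonzero at a union of five general lines. The singular quintics form an irreducible
hypersurface, so the zero locus of the determinant is not contained in it. Hence there is a smooth non-ordinary
plane quintic $C$. Let $g$ be its equation, and let $X_0\subset\bP^4$ be defined by
$$
g(x_1,x_2,x_3)+x_4\,h(x_0,\dots,x_4)=0,
$$
with $h$ a general quartic.

Away from $x_4=0$, being singular at a given point imposes five independent conditions on $h$. On $x_4=0$, the only
possible singular point is $v=(1:0:0:0:0)$, and $h(v)\neq0$ rules it out. So $X_0$ is smooth. The coefficient of
$(x_0\cdots x_4)^{p-1}$ in $(g+x_4h)^{p-1}$ is $1$ when $h=x_0x_1x_2x_3$, so it is nonzero for general $h$. Thus
$X_0$ is Frobenius split.

The divisor $x_4=0$ on $X_0$ is the cone over $C$, and it has multiplicity $5$ at $v$. Blow up $v$, which does not
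change $H^3$. The strict transform of the cone is a $\bP^1$-bundle $\rho\colon D\to C$, and its normal bundle has
degree $1-5=-4$ on the fibers. If $i$ denotes the inclusion of $D$, then $\rho_*i^*i_*\rho^*=-4$. So
$H^1_\cris(C)(-1)[1/p]$ embeds in $H^3_\cris(X_0)[1/p]$, which gives the required slope.

\emph{Step 2: the family.} We have $H^0(X_0,T_{X_0})=0$, and every first-order deformation of $X_0$ is a quintic.
Slice the space of quintics over $W(k)$ through $X_0$ and shrink. This gives a smooth affine $W(k)$-scheme $Y$, with
$Y_k$ irreducible, and a family $\mathscr{X}/Y$ of smooth quintics whose Kodaira--Spencer map is an isomorphism and
whose fibers over $Y_k$ are Frobenius split. It is formally \'etale over the moduli stack. The
$\mathrm{PGL}_5$-translates of $Y_k$ are dense among all quintics, so the generic fiber over $Y_k$ is ordinary by
Illusie's theorem~\cite{Illusie}. Its slopes are $0,1,2,3$, with multiplicities $1,101,101,1$ \cite[7.3]{BK}.

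Newton polygons jump in codimension one \cite[4.1]{dJO}. So there is a point $y\in Y_k$ of codimension one at which
the Newton polygon is not the generic one. Let $R=\sO_{Y_k,y}$, let $\kappa$ be its fraction field, and let
$X=\mathscr{X}_R$. Suppose that some lift of $X$ to $W(\Spec R)$ induces the canonical lift of $X_\kappa$.

\emph{Step 3: the Frobenius lift extends.} Let $A$ be the $p$-adic completion of $\sO_{Y,y}$, a regular local ring
of dimension two. Let $A'$ be the $p$-adic completion of $A_{(p)}$. By~\ref{subsec-moduli}, $A'$ has a Frobenius
lift $\phi$, and the canonical lift of $X_{\bar\kappa}$ is classified by a map $s\colon A'\to W(\bar\kappa)$ with
$s\phi=Fs$. Our supposition gives $s(A)\subset W(R)$.

We claim that $s^{-1}(W(R_\perf))=A$. If $s(b)\in W(R_\perf)$, then $b$ modulo $p$ lies in $\kappa\cap R_\perf=R$.
So $b=a+pb'$ with $a\in A$, and $s(b')\in W(R_\perf)$ because $R_\perf$ is perfect. Iterating gives $b\in A$. The
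claim implies $\phi(A)\subset A$.

Let $H=H^3_{\mathrm{dR}}(\mathscr{X}_A/A)[1/p]$. It has a Hodge filtration and a connection
$\nabla\colon H\to H\otimes_{\sO_Y}\Omega^1_{Y/W(k)}$. Since $\phi$ preserves $A$, it also has a horizontal
$\phi$-linear Frobenius $\Phi$, whose determinant is a unit in $A[1/p]$. Put $E=A'[1/p]$.

Katz's Newton--Hodge filtration \cite[2.4.2]{Katz} applies at any break point of the Newton polygon which lies on
the Hodge polygon at all points of the base. It gives the slope $0$ part $H_0\subset H$ and the slope $\leq1$ part
$H_1\subset H_E$, both stable under $\Phi$ and $\nabla$. Modulo $p$, the submodule $\Fil^i$ is the image of the
classes on which Frobenius is divisible by $p^i$ \cite[8.26]{BO}. Hence
$$
H=H_0\oplus\Fil^1,\qquad H_E=H_1\oplus\Fil^2_E.
$$
Put $N=H_1\cap\Fil^1_E$. It has dimension $101$.

\emph{Step 4: $N$ is stable under $\Phi$, with all slopes equal to $1$.} It suffices to show that, for the canonical
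lift of $X_{\bar\kappa}$, the slope $1$ part of $H^3_\cris$ lies in $\Fil^1$. This is a case of Moore's
theorem \cite[Theorem A]{Moore}, and it can be seen as follows. The crystalline Chern class~\cite{BI} gives a map
from $H^2$ of the $p$-completion of $R\Gamma(X_{\bar\kappa},\bG_m)$ to $H^3_\cris$. Frobenius acts on its image as
$p$. By~\ref{subsec-line-bundles}, every class comes from each truncation of the canonical lift, where the Chern
class is given by $\dlog\colon\sO^\times[-1]\to\Omega^{\geq1}$. So the image lies in $\Fil^1$. It spans
$H^2(X_{\bar\kappa},\Omega^1)$, by proposition~\ref{prop-lisse} and the vanishing of $H^3(\Omega^1)$. By
dimension, it spans the slope $1$ part.

\emph{Step 5: specialization.} Let $K$ be the fraction field of $A$, and let $V\subset H_K$ be the smallest subspace
with $N\subset V_E$. (This is modeled on the $\dagger$-hull of~\cite{DAddezio}.) We have $V\subset\Fil^1_K$. The
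annihilator of $V$ consists of the linear forms on $H_K$ which vanish on $N$, so $V$ is stable under $\Phi$. The
smallest subspace of $H_K$ whose $E$-span contains $H_1$ is $H_{0,K}\oplus V$. For the same reason it is stable
under $\nabla$.

Composing $\nabla$ with the projection along $V$ gives a $K$-linear map
$$
V\to H_{0,K}\otimes_{\sO_Y}\Omega^1_{Y/W(k)}
$$
which commutes with Frobenius. Its kernel $V'$ is therefore stable under $\Phi$. The map is $\nabla$ modulo
$\Fil^1$. By the Kodaira--Spencer isomorphism, Serre duality and $N\cong\Fil^1_E/\Fil^2_E$, its extension to $E$ is
bijective on $N$. Hence $(V/V')_E\cong N$.

The ring $A[1/p]$ is a principal ideal domain, so $V\cap H$ and $V'\cap H$ are $\Phi$-stable direct summands of
$H/H_0$. Their quotient $M$ is free of rank $101$, and the determinant of $\Phi$ on $M$ is a unit in $A[1/p]$. It is
thus $p^a$ times a unit of $A$, and $a=101$ because $M_E\cong N$.

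Finally, specialize along the Frobenius equivariant map $A\to W(\overline{k(y)})$ given by the universal property of
Witt vectors. Then $M$ becomes a subquotient of $H/H_0$ whose $101$ slopes have sum $101$. All slopes of $H/H_0$ at
$y$ are at least $1$, since the Newton polygon lies above the Hodge polygon. So the slope $1$ has multiplicity at
least $101$, and by Poincar\'e duality so does the slope $2$. The Newton polygon at $y$ is then the generic one,
contrary to the choice of $y$.
\end{proof}

\frenchspacing
\end{document}
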